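\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

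\title{Deformations of branched minimal hypersurfaces\\ and the persistence of branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Branch points of stable minimal hypersurfaces cannot, in general, be removed by perturbing the ambient metric. More precisely, every closed manifold of dimension $n+1\geq 3$ carries a $C^\infty$--open and $C^0$--dense set of metrics, each of which admits a closed, two-sided, strictly stable minimal hypersurface with a branch point of multiplicity $\lfloor n/2\rfloor+1$. This is derived from an extension of White's structure and bumpy metric theorems to non-degenerate branched minimal hypersurfaces, which are defined in terms of their Legendrian lifts. Within this class the multiplicity $\lfloor n/2\rfloor+1$ is optimal. On the lift the Jacobi operator is subelliptic, and the Nash--Moser theorem applies.
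\end{abstract}

\section{Introduction}\label{Sec_Introduction}

White \cite{White} showed that immersed minimal submanifolds form a manifold over the space of Riemannian metrics, and that for a generic metric they carry no Jacobi fields. In several situations a generic metric also eliminates singularities. This is the case for area-minimising hypersurfaces in dimension eight \cite{HardtSimon,Smale}, for embedded locally stable hypersurfaces in that dimension \cite{LiWang}, and for the branch points of prime closed minimal surfaces in manifolds of dimension at least four \cite{Moore}.

Stable minimal hypersurfaces which are allowed to cross themselves can have branch points in every dimension $n\geq 2$. These are the central difficulty in their regularity theory \cite{Wickramasekera,WangZhang}. It is natural to ask whether they, too, disappear for a generic metric. For discs in $\R^3$, Böhme and Tromba \cite{BohmeTromba} found that simple interior branch points survive perturbations of the boundary. For $n\geq3$ the branch set is a free boundary of codimension two. The constructions of Simon and Wickramasekera \cite{SimonWickramasekera}, Krummel \cite{Krummel}, and Franceschini, Mazzeo and Minter \cite{FMM} hold it in place by a symmetry, and \cite[§1.3]{FMM} poses the challenge of going beyond this. Donaldson \cite[§1]{Donaldson} solved the linear deformation problem and raised a nonlinear one, for maximal submanifolds. The recent works \cite{CLW,MazzeoParker} concern singularities modelled on non-flat cones.

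This article develops a deformation theory for branched minimal hypersurfaces in every dimension and multiplicity, with no symmetry. It answers the above question in the negative and determines which multiplicities persist. The underlying idea is due to He, Rzemieniecki and Walpuski \cite{HRW}, who study a harmonic multi-valued $1$--form on its graph, where the linearised equation is subelliptic. Here the Legendrian lift takes the place of the graph.

\medskip

Fix a closed manifold $M$ of dimension $n+1\geq3$. Write $\Met(M)$ for the space of Riemannian metrics with the $C^\infty$ topology, and $\pi\colon S^*M\to M$ for the contact manifold of co-oriented tangent hyperplanes. Given $g\in\Met(M)$, a Legendrian map $\iota\colon L\to S^*M$ amounts to a map $f=\pi\circ\iota$ together with a unit normal field $\nu$ along $f$.

\begin{definition}\label{Def_Branched}
A \textbf{non-degenerate branched hypersurface} is a Legendrian immersion $\iota\colon L\to S^*M$ of a closed connected $n$--manifold such that $f=\pi\circ\iota$ has finite fibres and $\dim\ker T_xf\leq2$ for every $x\in L$. Its \textbf{regular locus} $\Reg(\iota)$ is the set on which $f$ is an immersion, and its \textbf{ramification locus} is $\Ram(\iota):=L\setminus\Reg(\iota)$.
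\end{definition}

By the constant rank theorem, $\Reg(\iota)$ is dense. On it, denote by $A$ the shape operator, by $H=\operatorname{tr}A$ the mean curvature, and by $\vol_f$ the area density.

\begin{definition}
Let $\iota$ be a non-degenerate branched hypersurface and $g\in\Met(M)$.
\begin{enumerate}
\item $\iota$ is \textbf{minimal} if $H=0$ on $\Reg(\iota)$.
\item $\iota$ is \textbf{simple} if $f^{-1}(f(x))=\{x\}$ for some $x\in\Reg(\iota)$.
\item A \textbf{Jacobi field} is a function $\phi\in C^\infty(L)$ with $\Delta\phi+(|A|^2+\Ric(\nu,\nu))\phi=0$ on $\Reg(\iota)$.
\item $\iota$ is \textbf{strictly stable} if, for every non-zero $\phi\in C^\infty(L)$,
\[
 I(\phi):=\int_{\Reg(\iota)}\Big(|\nabla\phi|^2-\big(|A|^2+\Ric(\nu,\nu)\big)\phi^2\Big)\vol_f>0 .
\]
\end{enumerate}
\end{definition}

If $\iota$ is minimal, then $f$ defines a stationary integral varifold. The germ of $f$ at $x$ has as its tangent cone the hyperplane $\nu(x)^\perp$ with an integer \textbf{multiplicity} $e(x)\geq1$. The points with $e(x)\geq2$ are precisely those of $\Ram(\iota)$. They are true branch points, near which $|A|$ is unbounded; see Proposition~\ref{Prop_Structure}. The basic example is $w\mapsto(w^Q,\Re w^{Q+1})+O(|w|^{Q+2})$ in $\C\times\R$, which has $e(0)=Q$.

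\begin{theorem}\label{Thm_Deformation}
Let $\iota_0\colon L\to S^*M$ be a non-degenerate branched minimal hypersurface with respect to $g_0$. Its space of Jacobi fields $K$ is finite-dimensional. There are neighbourhoods $g_0\in\cU\subseteq\Met(M)$ and $0\in B\subseteq K$, a smooth family of Legendrian immersions $\iota(g,k)$ with $\iota(g_0,0)=\iota_0$, and a smooth map $\kappa\colon\cU\times B\to K$ with $\kappa(g_0,0)=0$ such that the following hold:
\begin{enumerate}
\item If $\kappa(g,k)=0$, then $\iota(g,k)$ is a non-degenerate branched minimal hypersurface with respect to $g$, and its space of Jacobi fields is isomorphic to $\ker\partial_k\kappa(g,k)$.
\item Up to reparametrisation, every non-degenerate branched minimal hypersurface sufficiently close to $(g_0,\iota_0)$ arises in this way.
\item If $\iota_0$ is simple, then $\partial_g\kappa(g_0,0)$ is surjective.
\end{enumerate}
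In particular, if $K=0$, then $\iota_0$ has a locally unique continuation to every metric near $g_0$.
\end{theorem}

\begin{remark}
Finiteness of the fibres separates branch points from conical singularities. The cone over the Clifford torus in $\R^4$ also lifts to a Legendrian immersion with $\dim\ker Tf\leq2$, but the fibre over its vertex is a torus.
\end{remark}

Since the branch set moves with the metric, the multiplicities can change. The following describes their generic behaviour.

\begin{theorem}\label{Thm_Generic}
For every $g$ outside a meagre subset of $\Met(M)$, every simple non-degenerate branched minimal hypersurface has the following properties:
\begin{enumerate}
\item It has no non-zero Jacobi field.
\item For every $Q\geq2$, the set $L_Q:=\{x\in L:e(x)\geq Q\}$ is a closed, possibly empty, submanifold of codimension $2(Q-1)$. In particular, $e\leq n/2+1$.
\end{enumerate}
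\end{theorem}

Every multiplicity permitted by this bound occurs, and cannot be perturbed away. Denote by $\mathfrak B_Q\subseteq\Met(M)$ the set of metrics which admit a simple non-degenerate branched minimal hypersurface with a point of multiplicity $Q$.

\begin{theorem}\label{Thm_Persistence}
Let $2\leq Q\leq n/2+1$.
\begin{enumerate}
\item\label{Thm_Persistence_Interior} The interior of $\mathfrak B_Q$ is dense in $\mathfrak B_Q$.
\item\label{Thm_Persistence_Stable} There is a $C^\infty$--open and $C^0$--dense subset of $\Met(M)$, each member of which admits a simple, strictly stable, non-degenerate branched minimal hypersurface with a point of multiplicity $Q$.
\end{enumerate}
\end{theorem}

\begin{cor}
On no closed manifold of dimension at least three are the closed two-sided stable minimal hypersurfaces of a generic metric free of branch points. Moreover, $\mathfrak B_Q$ has non-empty interior if $Q\leq n/2+1$, and is meagre otherwise. \qed
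\end{cor}

\begin{remark}
The upper bound on the multiplicity is asserted only within the class of Definition~\ref{Def_Branched}. Branch points at which the Legendrian lift fails to be immersed are not considered. The corollary's first assertion does not depend on this restriction.
\end{remark}

\paragraph{Sources of the methods.}
The quotient used in Section~\ref{Sec_MeanCurvature}, the bracket argument in Section~\ref{Sec_Hormander}, and the scheme of Section~\ref{Sec_Families} are adapted from \cite{HRW}. Minimal hypersurfaces have been regarded as Legendrian submanifolds before; see, e.g., \cite{BGG,RosenbergToubiana}. Partial Legendre transformations were applied to related regularity questions in \cite{KPS,KrummelFrequency}. The use of conformal variations follows \cite{White}, and the duality argument in Section~\ref{Sec_Variations} is modelled on the approximation theorem of Lax and Malgrange \cite{Lax}.

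\section{The mean curvature of a Legendrian immersion}\label{Sec_MeanCurvature}

This section expresses minimality as a scalar equation which is smooth across the ramification locus, and reduces Theorem~\ref{Thm_Deformation} to a statement about its linearisation.

Let $g\in\Met(M)$. At a unit vector $\nu$, the Levi-Civita connection identifies the contact hyperplane with $V\oplus V$, where $V=\nu^\perp$. The tangent space of a Legendrian immersion is the Lagrangian subspace $\Lambda=\{(Tf(a),\nabla_a\nu)\}$. For any Lagrangian $\Lambda\subseteq V\oplus V$ define top degree forms $v_i$ on $\Lambda$ by
\[
 \sum_i r^iv_i:=(\pr_1+r\,\pr_2)^*\vol_V|_\Lambda,
 \qquad\text{and set}\qquad
 \Theta:=v_0-v_2,\quad h:=v_1/\Theta .
\]
Where $\Theta\neq0$, the function $h$ is smooth and independent of the orientation of $V$. Recall that the tangent space of the Lagrangian Grassmannian at $\Lambda$ consists of the quadratic forms on $\Lambda$. The following piece of linear algebra is taken from \cite[§3, §4]{HRW}.

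\begin{prop}\label{Prop_LinearAlgebra}
Set $\delta:=\dim\ker\pr_1|_\Lambda$.
\begin{enumerate}
\item If $v_1=0$, then $\delta\neq1$, and $\Theta\neq0$ if and only if $\delta\in\{0,2\}$.
\item On $\{\Theta\neq0\}$, the function $h$ is monotone in the semi-definite directions.
\end{enumerate}
\end{prop}

\begin{proof}
With $P:=\pr_1\Lambda$, there is a symmetric endomorphism $A$ of $P$ such that $\Lambda=\{(a,Aa+b):a\in P,\ b\in P^\perp\}$. Hence $\sum r^iv_i$ is a non-zero multiple of $r^\delta\det(1+rA)$. If $\delta=0$ and $\operatorname{tr}A=0$, then $\Theta=(1+\frac12|A|^2)v_0$. This gives (1).

By density it suffices to prove (2) for $\delta=0$. In this case $h=\sigma_1/(1-\sigma_2)$, where $\sigma_j$ are the elementary symmetric functions of the eigenvalues $\lambda_i$ of $A$, and
\[
 (1-\sigma_2)^2\,\frac{\partial h}{\partial\lambda_i}
 =1+\tfrac12\big(|A|^2-\lambda_i^2\big)+\tfrac12(\sigma_1-\lambda_i)^2>0. \qedhere
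\]
\end{proof}

Now let $(g_0,\iota_0)$ be as in Theorem~\ref{Thm_Deformation}. Then $v_1$ vanishes on $\Reg(\iota_0)$, hence on $L$. Therefore $\mu:=|\Theta|$ is a smooth positive density on $L$, and
\[
 \rho:=v_0/\Theta\in C^\infty(L)
 \quad\text{satisfies}\quad
 \vol_f=\rho\mu
 \quad\text{and}\quad
 \rho=(1+\tfrac12|A|^2)^{-1}\ \text{on }\Reg(\iota_0).
\]

By the Legendrian neighbourhood theorem \cite[§2.5]{Geiges}, $\iota_0$ extends to a contact immersion of a neighbourhood of the zero section of $J^1L$. Denote by $\iota_\phi$ its composition with the $1$--jet of a small $\phi\in C^\infty(L)$. Every Legendrian immersion near $\iota_0$ is a reparametrisation of some $\iota_\phi$. The extension can be normalised so that $\epsilon\mapsto\pi\circ\iota_{\epsilon\phi}$ has normal speed $\phi$ at $\epsilon=0$. For $(g,\phi)$ near $(g_0,0)$ set
\[
 \cH(g,\phi):=h(T\iota_\phi)\in C^\infty(L).
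\]
This is a nonlinear differential operator of second order in $\phi$, whose coefficients are obtained by composition with the $1$--jet of $g$. It is therefore a smooth tame map \cite[Part II, §2]{Hamilton}.

\begin{prop}\label{Prop_Linearisation}
The following hold:
\begin{enumerate}
\item For every $(g,\phi)$ near $(g_0,0)$,
\[
 \partial_\phi\cH(g,\phi)\,\psi=-\dv_\mu\big(q(\rd\psi,\cdot)\big)+X\psi+c\psi,
\]
where $q$ is a non-negative symmetric bilinear form on $T^*L$, $X$ is a vector field, and $c$ is a function.
\item The \textbf{Jacobi operator} $\cJ:=\partial_\phi\cH(g_0,0)$ is symmetric with respect to $\mu$. On $\Reg(\iota_0)$,
\begin{equation}\label{Eq_Jacobi}
 \cJ=-\rho\,\big(\Delta+|A|^2+\Ric(\nu,\nu)\big)
 \qquad\text{and}\qquad q=\rho\,(f^*g_0)^{-1}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
On the regular locus $h=H/(1-\sigma_2)$, so \eqref{Eq_Jacobi} is the usual formula for the variation of $H$. It says that $\cJ\psi=-\dv_\mu(q(\rd\psi,\cdot))+(\cJ1)\psi$ on a dense set. By continuity this holds on $L$, which proves (2).

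Adding $\xi\otimes\xi$ to the Hessian of $\phi$ at a point moves $T\iota_\phi$ in a semi-definite direction, whose sign does not depend on $(g,\phi)$. By Proposition~\ref{Prop_LinearAlgebra}, $q$ is semi-definite of a fixed sign. This sign is determined by \eqref{Eq_Jacobi}.
\end{proof}

In particular, $K=\ker\cJ$ and $I(\phi)=\int_L\phi\,\cJ\phi\,\mu$. At any other zero of $\cH$, the linearisation is the corresponding Jacobi operator composed with multiplication by a positive function. The next three sections prove the following.

\begin{prop}\label{Prop_Invertible}
$K$ is finite-dimensional. Let $\Pi$ be the $L^2(\mu)$--orthogonal projection onto $K$. For $(g,\phi)$ near $(g_0,0)$, the operator $\partial_\phi\cH(g,\phi)+\Pi$ is invertible on $C^\infty(L)$, and the inverses form a smooth tame family.
\end{prop}

If $\iota_0$ is simple, then there is a small ball $W\subseteq M$ such that $U:=f^{-1}(W)$ is a non-empty subset of $\Reg(\iota_0)$ on which $f$ is an embedding. Replacing $g_0$ by $e^{2w}g_0$ replaces $H$ by $e^{-w}(H+n\,\partial_\nu w)$. Taking $w\in C^\infty_c(W)$ with $w\circ f=0$ shows that
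\begin{equation}\label{Eq_Forcing}
 C_c^\infty(U)\subseteq\big\{\partial_g\cH(g_0,0)\,\dot g:\ \dot g\text{ is supported in }W\big\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thm_Deformation} assuming Proposition~\ref{Prop_Invertible}]
The Nash--Moser inverse function theorem \cite[Part III, Theorem 1.1.1]{Hamilton} states that a smooth tame map between tame Fréchet spaces is a local diffeomorphism, provided that its derivatives on an open set have a smooth tame family of inverses. Apply it to $(g,\phi)\mapsto(g,\cH(g,\phi)+\Pi\phi)$. For $(g,k)$ near $(g_0,0)$ in $\Met(M)\times K$, this yields a unique small solution $\phi(g,k)$ of
\[
 \cH(g,\phi)+\Pi\phi=k .
\]
Set $\iota(g,k):=\iota_{\phi(g,k)}$ and $\kappa(g,k):=k-\Pi\phi(g,k)=\cH(g,\phi(g,k))$. The small zeros of $\cH$ correspond to the zeros of $\kappa$. At such a zero, $\Pi$ maps $\ker\partial_\phi\cH$ isomorphically onto $\ker\partial_k\kappa$. Together with Proposition~\ref{Prop_Structure}~(\ref{Prop_Structure_Open}), this proves (1) and (2).

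Since $\Pi\cJ=0$, differentiation gives $\partial_g\kappa(g_0,0)=\Pi\,\partial_g\cH(g_0,0)$. By \eqref{Eq_Forcing}, an element of $K$ orthogonal to the image vanishes on $U$. The operator $\cJ$ is elliptic on $\Reg(\iota_0)$, which is connected by Proposition~\ref{Prop_Structure}~(\ref{Prop_Structure_Connected}). By unique continuation \cite{Aronszajn}, this element is zero. This proves (3).
\end{proof}

\section{The structure of the projection map}\label{Sec_Structure}

This section describes a non-degenerate branched minimal hypersurface $\iota$ near a point $x\in\Ram(\iota)$ by means of a generating function.

By Proposition~\ref{Prop_LinearAlgebra}, $\dim\ker T_xf=2$. Choose coordinates $(t,y,s)\in\R^{n-2}\times\R^2\times\R$ centred at $f(x)$ such that $\operatorname{im}T_xf=\R^{n-2}$ and $\nu(x)^\perp=\ker\rd s$. Near $\iota(x)$, the manifold $S^*M$ has coordinates $(t,y,s,\tau,z)$ with contact form $\rd s-\tau\cdot\rd t-z\cdot\rd y$. The Lagrangian subspace $T_x\iota(T_xL)$ contains the $z$--plane. Therefore $(t,z)$ are coordinates on $L$ near $x$. The \textbf{generating function} $S(t,z):=y\cdot z-s$ satisfies
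\begin{equation}\label{Eq_Generating}
 y=S_z,\qquad \tau=-S_t,\qquad s=z\cdot S_z-S .
\end{equation}
Every nearby Legendrian immersion has a generating function in the same coordinates, which depends smoothly on it.

Let $Y:=S_{zz}$ be the Hessian in the $z$--variables. Then $\dim\ker Tf=\dim\ker Y$, and $Y(0)=0$. Where $\det Y\neq0$, the hypersurface is a graph $s=u(t,y)$, and differentiating \eqref{Eq_Generating} gives
\[
 D^2u=G\,Y^{-1}G^{T}-\begin{pmatrix}S_{tt}&0\\0&0\end{pmatrix}
 \qquad\text{with}\qquad G:=\begin{pmatrix}-S_{tz}\\ 1\end{pmatrix}.
\]
The minimal surface equation has the form $a:D^2u=b$, where $a>0$ and $b$ are smooth functions on $S^*M$. Multiplying it by $\det Y=\frac12Y:\adj Y$ turns it into
\begin{equation}\label{Eq_Slice}
 \mathsf A:Y=0
 \qquad\text{with}\qquad
 \mathsf A:=\adj(G^TaG)-\tfrac12\big(b+a^{tt}:S_{tt}\big)\adj Y .
\end{equation}
As a function of the $2$--jet of $S$, the left-hand side is a nowhere-vanishing multiple of $v_1$. This is clear where $\det Y\neq0$, and extends by continuity. Thus \eqref{Eq_Slice} is equivalent to $v_1=0$ on the whole chart. After shrinking the chart, $\mathsf A$ is positive definite. Hence the eigenvalues of $Y$ have opposite signs and comparable size, and
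\begin{equation}\label{Eq_Rho}
 \rho\asymp-\det Y\asymp|Y|^2 .
\end{equation}

Identify $\R^2=\C$, and write $\partial:=\frac12(\partial_{z_1}-i\partial_{z_2})$. For $Q\geq1$ set
\[
 \Psi_Q:=(\partial^2S,\ldots,\partial^QS),\qquad\text{which takes values in }\C^{Q-1}.
\]

\begin{prop}\label{Prop_Structure}
The following hold:
\begin{enumerate}
\item\label{Prop_Structure_Taylor} At every point $(t,z_0)$ of the chart, the first non-zero Taylor term of $z\mapsto S(t,z_0+z)$ of degree at least two has the form
\begin{equation}\label{Eq_Leading}
 \Re\big(c\,(z+\lambda\bar z)^{e+1}\big)\qquad\text{with}\qquad c\neq0,\quad|\lambda|<1,\quad e\geq1 .
\end{equation}
Moreover, $e\geq Q$ if and only if $\Psi_Q(t,z_0)=0$.
\item\label{Prop_Structure_Multiplicity} The tangent cone of the germ of $f$ at this point is $\nu^\perp$ with multiplicity $e$. If $e\geq2$, then $|A|$ is unbounded nearby.
\item\label{Prop_Structure_Connected} $\Reg(\iota)$ is connected and has full measure. The varifold defined by $f$ is stationary.
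\item\label{Prop_Structure_Open} Every Legendrian immersion close to $\iota$ which satisfies $v_1=0$ for a metric close to $g$ is a non-degenerate branched minimal hypersurface. Near $x$ its multiplicity is at most $e(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
(\ref{Prop_Structure_Taylor}) For fixed $t$, \eqref{Eq_Slice} is a linear elliptic equation for $S(t,\cdot)$ with smooth coefficients, and affine functions solve it. Suppose that all Taylor terms of degree at least two vanish. By strong unique continuation \cite{Aronszajn}, $S(t,\cdot)$ is affine near $z_0$. By \eqref{Eq_Generating}, $f$ is then constant on a disc, which is excluded. The first non-zero term is annihilated by the constant coefficient operator $\mathsf A(t,z_0):D^2$, so it has the form \eqref{Eq_Leading}. Its $z^{e+1}$--coefficient is $\frac12(c+\bar c\bar\lambda^{e+1})\neq0$. This gives the last assertion.

(\ref{Prop_Structure_Multiplicity}) After an affine change of the coordinates on $M$, all of $t,y,s,\tau,z$ vanish at the point in question. By \eqref{Eq_Leading},
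\[
 |t|+|y|\gtrsim|t|+|z|^e
 \qquad\text{and}\qquad
 |S|\lesssim|z|^{e+1}+|t|(|t|+|z|).
\]
Hence $s=o(|t|+|y|)$. The map $(t,z)\mapsto(t,y)$ has local degree $-e$ and non-positive Jacobian. Every small regular value therefore has exactly $e$ preimages. Since $\nu$ is continuous, this identifies the tangent cone. If $e\geq2$, then $\rho$ vanishes at the point, and $1+\frac12|A|^2=1/\rho$.

(\ref{Prop_Structure_Connected}) By \eqref{Eq_Leading}, $|Y(t,z)|\asymp|z-z_0|^{e-1}$ for $z$ near $z_0$. Thus $\Ram(\iota)$ meets each slice $\{t=\mathrm{const}\}$ in a discrete set, and so has measure zero. For suitable small $r$ and $r'$, the connected set $\{|t|<r',\ |z|=r\}$ lies in $\Reg(\iota)$. Every regular point with $|t|<r'$ and $|z|<r$ can be joined to it within its slice. Hence $\Ram(\iota)$ does not locally separate $L$, and $\Reg(\iota)$ is connected.

For a vector field $\xi$ on $M$, the vector field $q(f^*\xi^\flat,\cdot)$ is smooth on $L$. By \eqref{Eq_Jacobi} and $H=0$, its $\mu$--divergence is $\rho$ times the tangential divergence of $\xi$. Integration over $L$ proves stationarity.

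(\ref{Prop_Structure_Open}) The bound on $\dim\ker Tf$ is an open condition. The nearby generating function satisfies an equation of the form \eqref{Eq_Slice}, and its derivative $\partial^{e(x)+1}S$ has no zero near $x$. Hence \eqref{Eq_Leading} holds for it with $e\leq e(x)$. In particular, the fibres of its projection are discrete, and so finite.
\end{proof}

\section{Hörmander's condition}\label{Sec_Hormander}

This section shows that the degeneracy of $\cJ$ along the ramification locus is of finite type. A non-negative symmetric bilinear form $q$ on $T^*L$ is said to satisfy \textbf{Hörmander's condition} if the vector fields $q(\alpha,\cdot)$, $\alpha\in\Omega^1(L)$, and their iterated brackets span every tangent space.

\begin{prop}\label{Prop_Hormander}
The principal symbol $q$ of $\cJ$ satisfies Hörmander's condition. In the chart of Section~\ref{Sec_Structure},
\begin{equation}\label{Eq_Symbol}
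 q(\theta\cdot\rd t+\eta\cdot\rd z)\asymp|Y|^2|\theta|^2+|\eta|^2 .
\end{equation}
\end{prop}

\begin{proof}
There is nothing to prove at regular points. Let $x\in\Ram(\iota)$ and $e:=e(x)$.

\step{1}{The estimate \eqref{Eq_Symbol} holds.}
On the regular locus $\rd z=Y^{-1}(\rd y-S_{zt}\,\rd t)$, and $f^*g$ is comparable to $|\rd t|^2+|\rd y|^2$. By \eqref{Eq_Jacobi},
\[
 q\asymp\rho\,\big(|\theta-S_{tz}Y^{-1}\eta|^2+|Y^{-1}\eta|^2\big)\asymp\rho\,\big(|\theta|^2+|Y^{-1}\eta|^2\big).
\]
By \eqref{Eq_Rho}, and since the eigenvalues of $Y$ have comparable size, this is \eqref{Eq_Symbol}. It extends to the whole chart by continuity.

\step{2}{There is a vector field $Z=q(\alpha,\cdot)$ along which $\rho$ vanishes to order exactly $2e-2$ at $x$.}
By \eqref{Eq_Symbol}, the $zz$--block of $q$ is invertible and its $tz$--block is $O(|Y|)$. Hence $\alpha$ can be chosen such that $Z=\partial_{z_1}+\beta\cdot\partial_t$ near $x$, with $|\beta|\lesssim|Y|$. The integral curve of $Z$ through $x$ has the form $\gamma(r)=(t(r),(r,0))$, where
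\[
 |t'|\lesssim|Y\circ\gamma|\lesssim|r|^{e-1}+|t| .
\]
Grönwall's inequality gives $|t|\lesssim|r|^e$. Since $|Y(0,z)|\asymp|z|^{e-1}$, it follows that $|Y\circ\gamma|\asymp|r|^{e-1}$. Therefore $\rho\circ\gamma\asymp|r|^{2e-2}$.

\step{3}{The brackets span $T_xL$.}
For every vector field $\xi$ on $L$, \eqref{Eq_Jacobi} shows that $\rho\xi=q\big((f^*g)(\xi,\cdot),\cdot\big)$. By the previous step and the Leibniz rule,
\[
 \big(\operatorname{ad}_Z^{2e-2}(\rho\xi)\big)(x)=(Z^{2e-2}\rho)(x)\,\xi(x),
\]
and the scalar factor is non-zero.
\end{proof}

\section{Families of subelliptic operators}\label{Sec_Families}

This section completes the proof of Proposition~\ref{Prop_Invertible}. It relies on the following variant of the main result of \cite[§7]{HRW}, which allows for lower order terms and a kernel. Write $\|\cdot\|_k$ for the $H^k$--norm.

\begin{theorem}\label{Thm_Family}
Let
\[
 D_p\phi=-\dv_\mu\big(q_p(\rd\phi,\cdot)\big)+X_p\phi+c_p\phi
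\]
be a smooth tame family of operators with real coefficients on a closed manifold $L$. Suppose that $q_p\geq0$ for every $p$, and that $q_{p_0}$ satisfies Hörmander's condition. Let $\Pi$ be an $L^2$--orthogonal projection onto a finite-dimensional subspace of $C^\infty(L)$ such that $D_{p_0}+\Pi$ is injective on $C^\infty(L)$. Then $D_p+\Pi$ is invertible on $C^\infty(L)$ for $p$ near $p_0$, and the inverses form a smooth tame family.
\end{theorem}

Two known facts are used. First, there is an $\epsilon>0$ such that, uniformly for $p$ near $p_0$,
\begin{equation}\label{Eq_Subelliptic}
 \|\phi\|_\epsilon^2\lesssim\int_Lq_p(\rd\phi,\rd\phi)\,\mu+\|\phi\|_0^2 .
\end{equation}
This is Hörmander's estimate \cite{Hormander,Kohn} for the vector fields $q_p(\alpha_i,\cdot)$, where $\alpha_1,\ldots,\alpha_N$ span $T^*L$, combined with the Cauchy--Schwarz inequality for $q_p$. The constant depends only on finitely many derivatives of these fields and on a lower bound for a spanning set of brackets. In this uniform form the estimate is recorded in \cite[§7]{HRW}. Second, $D_{p_0}$ is hypoelliptic: a distribution $\phi$ is smooth on every open set on which $D_{p_0}\phi$ is smooth \cite[Chapter II]{OleinikRadkevich}.

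\begin{proof}[Proof of Proposition~\ref{Prop_Invertible} assuming Theorem~\ref{Thm_Family}]
By Proposition~\ref{Prop_Hormander} and \eqref{Eq_Subelliptic}, the $L^2$--unit ball of $K$ is bounded in $H^\epsilon$. Hence $K$ is finite-dimensional. Since $\cJ$ is symmetric, $\cJ+\Pi$ is injective. By Proposition~\ref{Prop_Linearisation}, Theorem~\ref{Thm_Family} applies with $p=(g,\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Family}]
The proof uses elliptic regularisation \cite{KohnNirenberg} and has three steps. Fix a non-negative Laplacian $\Delta_0$ on $L$, and set $D_{p,\lambda}:=D_p+\lambda\Delta_0$ for $\lambda\in[0,1]$. Denote by $|D_p|_k$ the $C^k$--norm of the coefficients of $D_p$. Restrict $p$ to a neighbourhood of $p_0$ on which \eqref{Eq_Subelliptic} holds and $|D_p|_2$ is bounded.

\step{1}{For every integer $k\geq0$, uniformly in $p$ and $\lambda$,}
\begin{equation}\label{Eq_Tame}
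 \|\phi\|_{k+\epsilon}\lesssim_k\|D_{p,\lambda}\phi\|_k+(1+|D_p|_{k+2})\|\phi\|_0 .
\end{equation}

Abbreviate $D:=D_{p,\lambda}$. Since $X_p$ is real, $|\langle X_p\phi,\phi\rangle|\lesssim\|\phi\|_0^2$. Therefore \eqref{Eq_Subelliptic} implies
\[
 \|\phi\|_\epsilon^2\lesssim|\langle D\phi,\phi\rangle|+\|\phi\|_0^2 .
\]
Apply this to $T\phi$, where $T=\chi\partial^\beta$, $|\beta|=k$, and $\chi$ is a cut-off function in a chart.

The commutator $[D,T]\phi$ contains terms $\partial^\gamma\phi$ with $|\gamma|\leq k$, whose coefficients involve at most $k+2-|\gamma|$ derivatives of those of $D$. It also contains terms with $|\gamma|=k+1$, whose coefficients involve at most one derivative. The latter contribute to $\langle[D,T]\phi,T\phi\rangle$ integrals of the form $\int a\,\partial^\gamma\phi\,\partial^\beta\phi$. Integrate by parts $2k+1$ times, always moving a derivative from the factor of order $k+1$ to the other one, until the two factors have been interchanged. This turns the integral into its negative, up to terms bounded by $\|a\|_{C^1}\|\phi\|_k^2$. Consequently,
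\[
 |\langle[D,T]\phi,T\phi\rangle|
 \lesssim_k\|\phi\|_k\sum_{i=0}^k(1+|D_p|_{i+2})\|\phi\|_{k-i}
 \lesssim_k\|\phi\|_k\big(\|\phi\|_k+|D_p|_{k+2}\|\phi\|_0\big),
\]
where the last step is interpolation. Summing over $T$ proves \eqref{Eq_Tame} with an additional term $\|\phi\|_k$ on the right. This term is absorbed by interpolating between $H^{k+\epsilon}$ and $L^2$.

\step{2}{For $(p,\lambda)$ near $(p_0,0)$, $\|\phi\|_0\lesssim\|(D_{p,\lambda}+\Pi)\phi\|_0$.}
Otherwise there are $(p_j,\lambda_j)\to(p_0,0)$ and $\phi_j$ with $\|\phi_j\|_0=1$ and $(D_{p_j,\lambda_j}+\Pi)\phi_j\to0$ in $L^2$. By \eqref{Eq_Tame}, a subsequence converges in $L^2$. The limit is a non-zero distributional solution of $(D_{p_0}+\Pi)\phi=0$. It is smooth by hypoellipticity, which contradicts the hypothesis.

\step{3}{Conclusion.}
The first two steps show that, with $\psi:=(D_{p,\lambda}+\Pi)\phi$,
\begin{equation}\label{Eq_TameInverse}
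 \|\phi\|_{k+\epsilon}\lesssim_k\|\psi\|_k+(1+|D_p|_{k+2})\|\psi\|_0 .
\end{equation}
For $\lambda>0$, the operator $D_{p,\lambda}+\Pi$ is elliptic of index zero. Being injective, it is bijective. For fixed $\psi$, the solutions are bounded in every $H^k$ as $\lambda\to0$. Hence $D_p+\Pi$ is bijective as well. Its inverse $R_p$ is tame by \eqref{Eq_TameInverse}. The identity $R_p-R_{p'}=R_p(D_{p'}-D_p)R_{p'}$ shows that $(p,\psi)\mapsto R_p\psi$ is continuous. A continuous tame family of inverses of a smooth tame family is smooth tame \cite[Part II, Theorem 3.1.1]{Hamilton}.
\end{proof}

\begin{remark}\label{Rmk_Spectrum}
By \eqref{Eq_Subelliptic} and hypoellipticity, the Friedrichs extension of $\cJ$ has discrete spectrum and smooth eigenfunctions. Suppose that $(g_j,\iota_j)\to(g,\iota)$ are minimal. The spectra of their Jacobi operators are uniformly bounded below. By \eqref{Eq_Tame}, normalised eigenfunctions with bounded eigenvalues subconverge smoothly to an eigenfunction of the limit. In particular, strict stability and the absence of Jacobi fields are open conditions. Simplicity is evidently open as well.
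\end{remark}

\section{Variations of the metric}\label{Sec_Variations}

This section proves Theorem~\ref{Thm_Generic}. The main point is that varying the metric away from a branch point suffices to control the jet of the generating function there.

Let $(g_0,\iota_0)$ be simple and minimal with $K=0$, and let $x\in\Ram(\iota_0)$. Fix a chart as in Section~\ref{Sec_Structure}. For $g$ near $g_0$, denote by $S^g$ the generating function of the continuation provided by Theorem~\ref{Thm_Deformation}.

\begin{prop}\label{Prop_Jets}
For every finite set $\mathcal I$ of pairs $(a,j)$, consisting of a multi-index $a$ and an integer $j\geq1$, the map
\[
 g\mapsto\big(\partial_t^a\partial^jS^g(0)\big)_{(a,j)\in\mathcal I}\in\C^{\mathcal I}
\]
has surjective derivative at $g_0$.
\end{prop}

\begin{proof}
By \eqref{Eq_Forcing}, every $\phi\in\cJ^{-1}C_c^\infty(U)$ is the normal speed of the continuation for some variation of the metric. By \eqref{Eq_Generating}, the contact form takes the value $-\dot S$ on the corresponding variation. Therefore $\dot S=m\phi$ for a fixed nowhere-vanishing function $m$.

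If the assertion fails, then there are $c_{a,j}\in\C$, not all zero, such that
\[
 \ell(\phi):=\Re\sum_{(a,j)\in\mathcal I}c_{a,j}\,\partial_t^a\partial^j(m\phi)(0)
\]
vanishes on $\cJ^{-1}C_c^\infty(U)$. The distribution $\Gamma:=\ell\circ\cJ^{-1}$ then vanishes on $U$. Since $\cJ$ is symmetric, it satisfies $\cJ\Gamma=\ell$. By hypoellipticity, $\Gamma$ is smooth on $L\setminus\{x\}$. By unique continuation, it vanishes on the connected dense set $\Reg(\iota_0)$. Therefore $\Gamma$ is supported at $x$; that is, it is a differential operator followed by evaluation at $x$.

Since $\ell=\Gamma\circ\cJ$, the top order symbol of $\ell$ is divisible by $q_x$. By \eqref{Eq_Symbol}, $q_x$ is a positive definite quadratic form in $\eta$ alone. The coefficient of $\theta^a$ in the top order symbol of $\ell$ is a real multiple of $\Re\big(c_{a,j}(\eta_1-i\eta_2)^j\big)$ for a single $j$. If it is non-zero, then it is a product of real linear factors, and so is not divisible by $q_x$. This is a contradiction.
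\end{proof}

\begin{lemma}\label{Lem_Sard}
Let $\Xi\colon\cU\times B\to\R^d$ be smooth, where $\cU\subseteq\Met(M)$ is open and $B$ is a finite-dimensional manifold. If the derivative of $\Xi$ is surjective at $(g_0,b_0)$, then, after shrinking $\cU$ and $B$ around this point, $0$ is a regular value of $\Xi(g,\cdot)$ for every $g$ outside a meagre set.
\end{lemma}

\begin{proof}
Choose a finite-dimensional space $E$ of symmetric tensors, and shrink $\cU$ and $B$, such that the derivative of $\Xi$ is everywhere surjective on $E\oplus TB$. For a compact $B'\subseteq B$, the set of those $g$ for which $\Xi(g,\cdot)$ has a critical zero in $B'$ is closed in $\cU$. By the finite-dimensional parametric transversality theorem, it meets every affine space $g+E$ in a null set. Hence it has empty interior.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Generic}]
There are countably many diffeomorphism types of $L$, and the space $\Met(M)\times C^\infty(L,S^*M)\times L$ is second countable. It therefore suffices to argue near a fixed simple minimal $(g_0,\iota_0)$ and a fixed point $x\in L$.

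By Theorem~\ref{Thm_Deformation}~(3), Lemma~\ref{Lem_Sard} applies to $\Xi=\kappa$. At a regular zero of $\kappa(g,\cdot)$ the endomorphism $\partial_k\kappa$ of $K$ is invertible, so there is no non-zero Jacobi field. This proves (1).

For (2) it now suffices to consider $K=0$ and $e(x)\geq Q$. By Proposition~\ref{Prop_Jets}, Lemma~\ref{Lem_Sard} applies to
\[
 \Xi(g;t,z):=(\partial^2S^g,\ldots,\partial^QS^g)(t,z)\in\C^{Q-1}.
\]
By Proposition~\ref{Prop_Structure}~(\ref{Prop_Structure_Taylor}), the zero set of $\Xi(g;\cdot)$ is the part of $L_Q$ in the chart.
\end{proof}

\section{Persistent branch points}\label{Sec_Persistence}

This section proves Theorem~\ref{Thm_Persistence} by combining the following two results. The first makes a given branch point persistent, and the second provides a branch point to start from.

\begin{prop}\label{Prop_Stabilise}
Let $(g_0,\iota_0)$ be simple and minimal, and let $x\in L$ have multiplicity $Q$ with $2\leq Q\leq n/2+1$. Every neighbourhood of $g_0$ contains a non-empty open set of metrics, each of which admits a simple non-degenerate branched minimal hypersurface close to $\iota_0$ with a point of multiplicity $Q$.
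\end{prop}

\begin{prop}\label{Prop_Example}
Let $Q\geq2$. Every $C^0$--neighbourhood in $\Met(M)$ contains a metric which admits a simple, strictly stable, non-degenerate branched minimal hypersurface with a point of multiplicity $Q$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{Thm_Persistence} assuming Propositions~\ref{Prop_Stabilise} and~\ref{Prop_Example}]
Assertion (\ref{Thm_Persistence_Interior}) is Proposition~\ref{Prop_Stabilise}. For (\ref{Thm_Persistence_Stable}), apply it to the hypersurfaces from Proposition~\ref{Prop_Example} and take the union of the resulting open sets. Strict stability is retained by Remark~\ref{Rmk_Spectrum}.
\end{proof}

Both propositions use the following modification of the metric. Let $O\subseteq\Reg(\iota)$ be the open set of those regular points which are the only preimage of their image, and let $\chi\in C_c^\infty(O)$. In a thin tubular neighbourhood of $f(\operatorname{supp}\chi)$, with signed distance function $r$, set $w:=\frac1{2n}\chi r^2$ and cut it off in $r$. Passing from $g$ to $e^{2w}g$ changes neither $f^*g$ nor $A$, and decreases $\Ric(\nu,\nu)$ by $\chi$. Thus $\iota$ remains minimal and
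\begin{equation}\label{Eq_Potential}
 \cJ\quad\text{is replaced by}\quad\cJ+\rho\chi .
\end{equation}
The change of metric can be made arbitrarily $C^0$--small by using a thinner neighbourhood. For a fixed neighbourhood, it is $C^\infty$--small if $\chi$ is.

\begin{proof}[Proof of Proposition~\ref{Prop_Stabilise}]
The proof has two steps.

\step{1}{It can be assumed that $K=0$.}
Choose a non-zero $\chi\in C_c^\infty(O)$ with $\chi\geq0$. Suppose that $\cJ+\lambda_j\rho\chi$ has a normalised null vector $\phi_j$ for a sequence $0\neq\lambda_j\to0$. By Remark~\ref{Rmk_Spectrum}, a subsequence converges to a non-zero $\phi\in K$. Pairing the equation with $\phi$ gives $\int\rho\chi\phi_j\phi\,\mu=0$, and hence $\int\rho\chi\phi^2\mu=0$. This contradicts unique continuation. Therefore an arbitrarily small change of the form \eqref{Eq_Potential} removes all Jacobi fields.

\step{2}{After a small change of the metric, $\Psi_Q$ has a transverse zero.}
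Since $n-2\geq2(Q-2)$, the surjective maps are dense among the real linear maps $\R^{n-2}\to\C^{Q-2}$. By Proposition~\ref{Prop_Jets} and the submersion theorem, applied on a finite-dimensional family of metrics, there is a metric $g_1$ arbitrarily close to $g_0$ whose continuation satisfies
\[
 \Psi_Q(0)=0\qquad\text{and}\qquad\partial_t\Psi_{Q-1}(0)\colon\R^{n-2}\to\C^{Q-2}\ \text{is surjective}.
\]
By Proposition~\ref{Prop_Structure}~(\ref{Prop_Structure_Taylor}) and~(\ref{Prop_Structure_Open}), the multiplicity at $0$ is exactly $Q$. Hence the derivative of $\Psi_{Q-1}$ in the $z$--directions vanishes at $0$. By \eqref{Eq_Leading}, the derivative of the remaining component $\partial^QS$ in the $z$--directions is a non-zero multiple of
\[
 z\mapsto c\,\omega+\bar c\,\bar\lambda^Q\,\bar\omega\qquad\text{with}\qquad\omega:=z+\lambda\bar z .
\]
This is invertible because $|\lambda|<1$. Therefore the derivative of $\Psi_Q$ at $0$ is surjective.

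Consequently, for every $g$ near $g_1$, the map $\Psi_Q$ of the continuation has a zero near $0$. The multiplicity there is at least $Q$. By Proposition~\ref{Prop_Structure}~(\ref{Prop_Structure_Open}), it is equal to $Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Example}]
Let $g\in\Met(M)$. Each of the following three steps changes $g$ by an arbitrarily $C^0$--small amount.

\step{1}{There is a non-degenerate branched hypersurface which is minimal near its ramification locus, has multiplicity $Q$ there, and otherwise crosses itself only in transverse double points.}
Let $\Sigma\subseteq\C\times\R^{n-1}$ be the unit sphere, with points $(\zeta,v)$, and let $R:=\{\zeta=0\}\subseteq\Sigma$. Embed $\Sigma\times\R$ into a chart of $M$, and denote the last coordinate by $s$. Near $R\times\{0\}$ use the coordinates $(v/|v|,\zeta,s)\in R\times\C\times\R$. After an isotopy of the embedding, the three coordinate fields of $(\zeta,s)$ form a $g$--orthonormal frame of the normal bundle of $R$. A $C^0$--small change of $g$ then makes it equal to the product metric $g|_R+|\rd\zeta|^2+\rd s^2$ near $R$.

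Set
\[
 L:=\{(w,v)\in\C\times\R^{n-1}:|w|^{2Q}+|v|^2=1\}
 \qquad\text{and}\qquad
 f_0(w,v):=(w^Q,v,\Re w^{Q+1}).
\]
Over a point of $\Sigma\setminus R$, the heights of the $Q$ sheets are the real parts of $Q$ distinct points on a circle centred at $0$. At most two of them agree. If two do, then the imaginary parts differ, and so do the derivatives of the heights in $\arg w$. Thus, away from $w=0$, the map $f_0$ is an immersion with only transverse double points.

The Weierstrass representation with Gauss map $bw$, where $b:=\frac{Q+1}{2Q}$, shows that
\[
 w\mapsto\Big(w^Q-\tfrac{b^2Q}{Q+2}\,\bar w^{Q+2},\ \Re w^{Q+1}\Big)
\]
is a minimal surface in $\C\times\R$. Its Gauss map is a local diffeomorphism at $w=0$, so its Legendrian lift is immersed. The multiplicity at $w=0$ is $Q$.

Define $f$ by adding to the $\zeta$--coordinate of $f_0$ the term $-\frac{b^2Q}{Q+2}\bar w^{Q+2}$, multiplied by a standard cut-off function supported in $|w|\leq\delta$. Rescale $(w,\zeta,s)$ by $(r^{-1},r^{-Q},r^{-Q-1})$ on the region $|w|\asymp r\lesssim\delta$. This leaves $f_0$ unchanged, and $f$ differs from it by $O(r^2)$ in $C^1$. For small $\delta$, therefore, $f$ is again an immersion with only transverse double points away from $w=0$, and it is transverse to $\partial_s$ there. Near $w=0$, it is the product of $R$ with the above minimal surface. The upward co-orientation defines the required Legendrian immersion $\iota$.

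\step{2}{The metric can be changed so that $\iota$ is minimal.}
The support of $H$ is a compact subset of $\Reg(\iota)$. Cover its image by finitely many small balls, disjoint from $R$, in each of which $f(L)$ consists of one sheet or two transverse sheets. Consider one ball and one sheet $\{x_1=0\}$ in it. Let $x_2$ be a defining function of the other sheet if there is one, and otherwise any function with $\rd x_1\wedge\rd x_2\neq0$. For $k$ compactly supported in the ball, replace $g$ by
\[
 g':=g+x_1k\ \rd x_2\otimes\rd x_2 .
\]

Along $\{x_1=0\}$ the metric is unchanged. The mean curvature of this sheet changes by
\[
 \tfrac12\,k\,(\partial_\nu x_1)\,\big|\rd x_2|_{\{x_1=0\}}\big|^2 ,
\]
and the factor multiplying $k$ is nowhere zero. Hence $k$ can be chosen along this sheet so that $H$ is replaced by $(1-\chi)H$, for any given cut-off function $\chi$. Taking $k$ to be supported very close to the sheet makes $g'-g$ small in $C^0$.

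The metrics $g$ and $g'$ induce the same metric on every level set of $x_2$, and have the same orthogonal trajectories to these level sets. The mean curvature of $\{x_2=0\}$ is therefore multiplied by the positive function $|\rd x_2|_{g'}/|\rd x_2|_g$.

Thus the modification makes $H$ vanish on a prescribed compact part of one sheet, and keeps it zero wherever it already was. Finitely many such modifications achieve $H=0$.

\step{3}{The metric can be changed so that $\iota$ is strictly stable.}
The set $O$ has full measure in $L$; in particular, $\iota$ is simple. Choose non-negative $\chi_j\in C_c^\infty(O)$ which tend to $\infty$ locally uniformly on $O$. By \eqref{Eq_Potential}, it suffices to show that $\cJ+\rho\chi_j$ is positive for some $j$. If not, there are $\phi_j$ with $\|\phi_j\|_0=1$ and
\[
 \int_L\big(q(\rd\phi_j,\rd\phi_j)+\rho\chi_j\phi_j^2\big)\mu\leq\max|\cJ1| .
\]
By \eqref{Eq_Subelliptic}, a subsequence converges in $L^2$ to a function of norm one. Since $\rho>0$ on $O$, the limit vanishes almost everywhere on $O$. This is impossible.
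\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Aronszajn} N.~Aronszajn. \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}. J. Math. Pures Appl. 36 (1957).

\bibitem{BohmeTromba} R.~Böhme and A.~J.~Tromba. \emph{The index theorem for classical minimal surfaces}. Ann. of Math. 113 (1981).

\bibitem{BGG} R.~Bryant, P.~Griffiths, and D.~Grossman. \emph{Exterior differential systems and Euler--Lagrange partial differential equations}. University of Chicago Press, 2003.

\bibitem{CLW} A.~Carlotto, Y.~Li, and Z.~Wang. \emph{Observing minimal submanifolds with isolated singularities on open sets of metrics}. arXiv:2610.22229.

\bibitem{Donaldson} S.~Donaldson. \emph{Deformations of multivalued harmonic functions}. Q. J. Math. 72 (2021).

\bibitem{FMM} F.~Franceschini, R.~Mazzeo, and P.~Minter. \emph{Minimal surfaces with stratified branching sets}. arXiv:2603.27168.

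\bibitem{Geiges} H.~Geiges. \emph{An introduction to contact topology}. Cambridge University Press, 2008.

\bibitem{Hamilton} R.~S.~Hamilton. \emph{The inverse function theorem of Nash and Moser}. Bull. Amer. Math. Soc. 7 (1982).

\bibitem{HardtSimon} R.~Hardt and L.~Simon. \emph{Area minimizing hypersurfaces with isolated singularities}. J. Reine Angew. Math. 362 (1985).

\bibitem{HRW} S.~He, J.~Rzemieniecki, and T.~Walpuski. \emph{Harmonic multi-valued $1$--forms and deformations of branched covers of special Lagrangians}. arXiv:2611.32284.

\bibitem{Hormander} L.~Hörmander. \emph{Hypoelliptic second order differential equations}. Acta Math. 119 (1967).

\bibitem{KPS} H.~Koch, A.~Petrosyan, and W.~Shi. \emph{Higher regularity of the free boundary in the elliptic Signorini problem}. Nonlinear Anal. 126 (2015).

\bibitem{Kohn} J.~J.~Kohn. \emph{Pseudo-differential operators and hypoellipticity}. Proc. Sympos. Pure Math. 23 (1973).

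\bibitem{KohnNirenberg} J.~J.~Kohn and L.~Nirenberg. \emph{Non-coercive boundary value problems}. Comm. Pure Appl. Math. 18 (1965).

\bibitem{Krummel} B.~Krummel. \emph{Existence and regularity of multivalued solutions to elliptic equations and systems}. Comm. Anal. Geom. 27 (2019).

\bibitem{KrummelFrequency} B.~Krummel. \emph{Constant frequency and the higher regularity of branch sets}. Preprint, 2014.

\bibitem{Lax} P.~D.~Lax. \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}. Comm. Pure Appl. Math. 9 (1956).

\bibitem{LiWang} Y.~Li and Z.~Wang. \emph{Minimal hypersurfaces for generic metrics in dimension $8$}. arXiv:2205.01047.

\bibitem{MazzeoParker} R.~Mazzeo and G.~J.~Parker. \emph{Nonproduct minimal submanifolds with cylindrical tangent cones}. arXiv:2610.20862.

\bibitem{Moore} J.~D.~Moore. \emph{Bumpy metrics and closed parametrized minimal surfaces in Riemannian manifolds}. Trans. Amer. Math. Soc. 358 (2006).

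\bibitem{OleinikRadkevich} O.~A.~Ole\u{\i}nik and E.~V.~Radkevi\v{c}. \emph{Second order equations with nonnegative characteristic form}. Plenum Press, 1973.

\bibitem{RosenbergToubiana} H.~Rosenberg and E.~Toubiana. \emph{Complete minimal surfaces and minimal herissons}. J. Differential Geom. 28 (1988).

\bibitem{SimonWickramasekera} L.~Simon and N.~Wickramasekera. \emph{Stable branched minimal immersions with prescribed boundary}. J. Differential Geom. 75 (2007).

\bibitem{Smale} N.~Smale. \emph{Generic regularity of homologically area minimizing hypersurfaces in eight-dimensional manifolds}. Comm. Anal. Geom. 1 (1993).

\bibitem{WangZhang} G.~Wang and X.~Zhang. \emph{Regularity of branched stable minimal immersed hypersurfaces}. arXiv:2607.29632.

\bibitem{White} B.~White. \emph{The space of minimal submanifolds for varying Riemannian metrics}. Indiana Univ. Math. J. 40 (1991).

\bibitem{Wickramasekera} N.~Wickramasekera. \emph{A regularity and compactness theory for immersed stable minimal hypersurfaces of multiplicity at most $2$}. J. Differential Geom. 80 (2008).

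\end{thebibliography}

\end{document}
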